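\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Xscr}{\mathscr{X}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\tp}{{}^t\!}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem{theointro}{Theorem}
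\numberwithin{equation}{subsection}

\begin{document}

\title{Reducible points on eigenvarieties for unitary groups and endoscopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the points of the ordinary eigenvariety of a unitary group at which the Galois representation is the sum of two polarized representations.
Under a hypothesis on the $p$-adic image and two genericity hypotheses, we prove that both summands are $p$-adically automorphic, so that the point lies on an endoscopic family.
This is a form of the irreducibility conjecture for automorphic Galois representations which also covers non-classical points.
The rank is arbitrary, and the summands are not assumed to be residually irreducible or residually automorphic.
The proof combines Taylor--Wiles patching with a self-duality of the cohomology of a Shimura variety which comes from complex conjugation.
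\end{abstract}

\tableofcontents

\section{Introduction}

Fix an integer $n\geq 3$, a prime $p>n$ and an isomorphism $\iota:\Qpbar\to\mathbb{C}$.
Let $F\subset\mathbb{C}$ be an imaginary CM field, unramified at all finite places over its maximal totally real subfield $F^+$.
Let $S$ be a finite set of finite places of $F^+$, all split in $F$, containing those above $p$.
Above each split place $v$ we choose a place $\tilde v$ of $F$.
Write $c$ for complex conjugation and $\epsilon$ for the cyclotomic character.
We call a representation $\rho$ of $G_{F,S}$ \emph{polarized} if, in some basis,
\[ \tp\rho(cgc)\,\rho(g)=\epsilon(g)^{1-n}\qquad\text{for all } g. \]

Let $\pi$ be a regular algebraic, $\iota$-ordinary, cuspidal representation of $\GL_m(\A_F)$, unramified outside $S$, with $\pi^c\simeq\pi^\vee\otimes|\det|^{m-n}$.
Its Galois representation $r_\iota(\pi)$ is polarized \cite{BCsign}.
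For $v\mid p$ it has a $G_{F_{\tilde v}}$-stable flag, whose successive quotients are characters $\chi_{v,1},\dots,\chi_{v,m}$ of increasing Hodge--Tate weights.
The trace and these characters define a point of $\operatorname{Spec}P_m$, where $P_m$ is the universal ring for pseudocharacters and tuples of characters having the same reduction.
We call such points \emph{cuspidal}, and we call their Zariski closure the \emph{ordinary eigenvariety} $\Xscr_m$.
Up to a twist, it consists of the Hida families on definite unitary groups whose general member has cuspidal base change \cite{Ger}.
Every $\Qpbar$-point of $\Xscr_m$ carries a semisimple representation $\rho$ and characters $\chi=(\chi_{v,i})$.

The representation $r_\iota(\pi)$ is conjectured to be irreducible; see \cite{BLGGT,PT,Dai} for results obtained from compatible systems.
Bella\"iche and Chenevier \cite{BCsign} and Ta\"ibi \cite{Tai} got around this conjecture by moving on an eigenvariety to points where irreducibility can be checked locally.
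Ta\"ibi determined in this way the image of complex conjugation in most self-dual cases, and Caraiani and Le Hung \cite{CLH} later treated the general case.
These arguments leave open the question of \emph{where} on an eigenvariety the representation is reducible.
It is reducible wherever $\Xscr_n$ crosses an endoscopic family, and Ribet's method \cite{Rib} turns such crossings into Selmer classes; see \cite{HP} for families of Yoshida lifts.
One expects the converse.

\begin{conj}
If the representation at a point of $\Xscr_n$ is a sum of polarized irreducible representations $\rho_i$ of dimension $n_i$, then each $\rho_i$ comes from a point of $\Xscr_{n_i}$.
\end{conj}

At a cuspidal point this excludes any such decomposition, by \cite{JS}.
At a non-classical point there is neither a compatible system nor a complex $L$-function to work with.
Questions of this kind were studied by Hida and Tilouine \cite{HT} for $\mathrm{GSp}_4$, where the summands have dimension two.
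In higher dimension, automorphy lifting theorems such as \cite{Ger,Tho,ANT} apply to $\rho_i$ only if its reduction is already known to be automorphic.
We prove the following case, with no such hypothesis.

\begin{theointro}\label{thmA}
Let $x=(\rho,\chi)$ be a $\Qpbar$-point of $\Xscr_n$ such that $\rho=\rho_1\oplus\rho_2$, with $\rho_i$ polarized of dimension $n_i\geq1$. Assume the following.
\begin{itemize}
\item[(i)] On every open subgroup of $G_{F(\zeta_{p^\infty})}$, the representations $\rho_1$ and $\rho_2$ are irreducible and non-isomorphic. Some element of $\rho(G_{F(\zeta_{p^\infty})})$ has $n$ distinct eigenvalues.
\item[(ii)] For $v\mid p$ and $i<j$, we have $\chi_{v,i}/\chi_{v,j}\neq1,\epsilon$. For the other $v\in S$, we have $\Hom_{G_{F_{\tilde v}}}(\rho,\rho(1))=0$.
\item[(iii)] There is an odd prime $\ell$, not below $S$ and totally split in $F$, such that at each place above $\ell$ the Frobenius eigenvalues of $\bar\rho$ satisfy $\alpha_i/\alpha_j\neq\ell$ for $i\neq j$.
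\end{itemize}
Then $\rho_i$, together with those $\chi_{v,j}$ which occur in it (in their given order), is a point of $\Xscr_{n_i}$, for $i=1,2$.
Moreover $x$ lies on an irreducible family, finite and surjective over a component of weight space, in which the sums $r_\iota(\pi_1)\oplus r_\iota(\pi_2)$ of two cuspidal points are Zariski dense.
\end{theointro}

Only (iii) concerns the residual representation.
It holds as soon as $\zeta_p$ is not in the Galois closure over $\Q$ of the extension of $F$ cut out by $\mathrm{ad}\,\bar\rho$, so $\bar\rho$ may well be a sum of characters.
The theorem has a classical consequence in which the weights of the two summands may overlap, as they can for limits of discrete series.

\begin{theointro}\label{thmB}
In the situation of Theorem \ref{thmA}, suppose that for each $i$ the characters attached to $\rho_i$ are de Rham, with strictly increasing Hodge--Tate weights at every embedding.
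Then $\rho_i=r_\iota(\pi_i)$ for a regular algebraic cuspidal $\pi_i$.
In particular no cuspidal representation of $\GL_n(\A_F)$, regular or not, has $\rho$ as its Galois representation.
\end{theointro}

We do not prove the whole conjecture.
The argument does not treat three or more summands, and it says nothing about points of positive slope.

Here is the idea of the proof.
One would like to show that ``$R=\mathbb T$'' at $x$, since the deformations of $\rho$ include those of the two summands.
Patching alone cannot do this.
We choose Taylor--Wiles primes so that the patched space is contained, up to a smooth factor and the involution $z\mapsto-z$, in the variety
\[ Bz=0,\qquad B\in\mathrm M_h,\quad z\in\A^h, \]
where $h$ is the dimension of a Selmer group for $\Hom(\rho_2,\rho_1)$.
For $h\geq1$ this variety has two components, and the reducible representations form the component $z=0$.
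The automorphic locus is a union of components, but a generically irreducible family through $x$ only accounts for the other one.

Suppose that this other component were the whole automorphic locus.
Along the divisor where it meets $z=0$, the reducibility ideal is generated by a uniformizer, and we show that no Galois-stable lattice can then be conjugate self-dual.
On the other hand the cohomology of a Shimura variety provides such a lattice, by Poincar\'e duality and the action of complex conjugation on the variety.
This is the action which Taylor used in \cite{Tay}.
So the reducible component is automorphic.
On that component one may twist $\rho_1$ and leave $\rho_2$ alone, and \cite{JS} then shows that it is endoscopic.

Patching at a point of characteristic zero is due to Pan \cite{Pan} and Newton--Thorne \cite{NT}, and patching with ultrafilters to Scholze \cite{Sch}.
We also use the generalized matrix algebras of \cite{BC}.

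Throughout, $d=[F^+:\Q]$, and $E/\Q_p$ is a finite extension with ring of integers $\Ocal$, enlarged when necessary.
Frobenius elements are geometric, and $\epsilon$ has Hodge--Tate weight $-1$.
The point $x$ of Theorem \ref{thmA} is fixed, and $\rho$ is written over $E$ in block diagonal, polarized form.

\section{Results quoted on unitary groups and their Shimura varieties}

Choose $a\in F^+$ negative under the given embedding in $\mathbb R$ and positive under the others.
Let $\mathbf G$ be the restriction to $\Q$ of the unitary group of the hermitian form $\mathrm{Diag}(1,\dots,1,a,a)$ on $F^n$.
Let $X$ be the conjugacy class of $z\mapsto\mathrm{Diag}(1,\dots,1,z/\bar z,z/\bar z)$, placed at the given embedding.
This Shimura datum is of abelian type.
Since $F^+\neq\Q$, the varieties $\Sh_K$ are projective. They have dimension $2n-4$ and canonical models over $F$.

At an inert place $v$ we always take $K_v$ to be the stabilizer of a self-dual lattice; one exists because $a^2$ is a norm.
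At a split place we identify the unitary group with $\GL_n(F_{\tilde v})$.
We use three facts.

\begin{itemize}
\item[(Q1)] An automorphic representation $\pi$ contributing to the cohomology of $\Sh_K$ has a regular algebraic base change $\Pi=\boxplus_j\Pi_j$, where the $\Pi_j$ are discrete and conjugate self-dual.
If the $\Pi_j$ are cuspidal, then $\pi_v\simeq\Pi_{\tilde v}$ at every split place.
Conversely, let $\Pi$ be regular algebraic, conjugate self-dual, cuspidal and unramified at the inert places.
Then its isotypic part in the cohomology with the matching coefficient system consists of $\binom n2$ copies of $\bigotimes_{v\text{ split}}\Pi_{\tilde v}^{K_v}$, in the middle degree.

\item[(Q2)] If $K$ is neat and hyperspecial above $\ell$, the localization of $H^*(\Sh_K,\overline{\mathbb F}_p)$ at Hecke eigenvalues satisfying (iii) is concentrated in the middle degree.

\item[(Q3)] There are an integer $w$ and a representation $\rr$ of $\GL_n$, equal to $\wedge^2$ or to its dual according to conventions, with the following property.
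Let $u$ be a place of $F$ above a totally split prime different from $p$, at which $K$ is hyperspecial.
Then $\mathrm{Frob}_u$, acting on $H^*(\Sh_{K,\overline F},\Qpbar)$, is annihilated by the Hecke polynomial.
This polynomial specializes at $\Pi$ to the characteristic polynomial of $(\rr\circ r_\iota(\Pi)\otimes\epsilon^w)(\mathrm{Frob}_u)$.
\end{itemize}

Fact (Q1) follows from Matsushima's formula and \cite[Theorem 1.7.1]{KMSW}; the number $\binom n2$ is the size of a discrete series packet of $\mathrm U(n-2,2)$.
Like Arthur's book, \cite{KMSW} relies on the twisted weighted fundamental lemma.
Base change under ramification hypotheses like ours is also treated directly in \cite[\S5]{Lab}.
Fact (Q2) is the main theorem of Yang and Zhu \cite{YZ}, which extends \cite{CS} and applies because $p>n$.
Fact (Q3) is the congruence relation, proved for abelian type in \cite{DHKZ}.

\section{The ordinary eigenvariety and its self-duality}

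\subsection{Hida theory}

For a split place $v$ with uniformizer $\varpi_v$, let $J_{v,N}$ be the group of $g\in\GL_n(\Ocal_{F_{\tilde v}})$ such that $\varpi_v^{N(i-j)}$ divides $g_{ij}$ for all $i>j$.
We prefer these groups to the usual ones because they are conjugate to their transposes by diagonal matrices.

Fix a large integer $b$, and put $\Lambda=\Ocal[[\prod_{v\mid p}(1+\varpi_v^b\Ocal_{F_{\tilde v}})^n]]$, a power series ring in $nd$ variables.
For $N\geq b$, let $\Lambda_N$ be the group ring of the quotient by $\prod_{v\mid p}(1+\varpi_v^N\Ocal_{F_{\tilde v}})^n$.
Fix integers $f_v\geq0$ for $v\in S$, $v\nmid p$.
Let $Q$ be a finite set of split places, outside $S$ and not above $\ell$, whose norms are $\equiv1\bmod p^N$.
We define a level $K$ at the split places as follows.
\begin{itemize}
\item For $v\mid p$, take the elements of $J_{v,N}$ whose diagonal entries are $\equiv1\bmod\varpi_v^N$.
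\item For the other $v\in S$, take the elements of $\GL_n(\Ocal_{F_{\tilde v}})$ with last row $\equiv(0,\dots,0,1)\bmod\varpi_v^{f_v}$.
\item For $v\in Q$, take the kernel of the surjection $J_{v,1}\to(\Z/p^N)^n$ given by the diagonal entries.
\item Elsewhere take $\GL_n(\Ocal_{F_{\tilde v}})$.
\end{itemize}
Since $b$ is large, all the levels which occur below are neat.

For $v\mid p$ or $v\in Q$ we have commuting operators $[K_vtK_v]$, where $t=\mathrm{Diag}(t_i)$ and each $t_i/t_{i+1}$ is integral.
Localize $H^{2n-4}(\Sh_{K,\overline F},\Ocal)$ at the maximal ideal defined by $x$ in the algebra generated by the spherical operators at split places and the operators at $p$.
Let $H(N,Q)$ be the summand of this localization on which the operators at $Q$ are invertible.
On $H(N,Q)$ the operators at $v$ extend to an action $(\psi_{v,1},\dots,\psi_{v,n})$ of $(F_{\tilde v}^\times)^n$.
We put $\chi_{v,i}=\epsilon^{1-i}\cdot(\psi_{v,i}\circ\mathrm{Art}^{-1})$.
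Let $F'$ be the Galois closure of $F$ over $\Q$.

\begin{prop}\label{hida}
\begin{enumerate}
\item The module $H(N,Q)$ is free over $\Lambda_N[(\Z/p^N)^{n|Q|}]$.
Its coinvariants under $(\Z/p^N)^{n|Q|}$ form the localized cohomology of Iwahori level at $Q$.
The module $\HH=\varprojlim_NH(N,\emptyset)$ is finite free over $\Lambda$.
It specializes to the $H(N,\emptyset)$, and to classical ordinary cohomology at every dominant arithmetic weight.
\item There is a continuous pseudocharacter $T$ of $G_{F,S\cup Q}$, with values in the Hecke algebra of $H(N,Q)$, which matches the spherical operators. It satisfies
\begin{align}
&T(cgc)=\epsilon(g)^{1-n}T(g^{-1}),\label{idpol}\\
&T|_{G_{F_{\tilde v}}}=\textstyle\sum_i\chi_{v,i}&&(v\mid p\text{ or }v\in Q),\label{idsum}\\
&T\big((g_1-\chi_{v,1}(g_1))\cdots(g_n-\chi_{v,n}(g_n))\,g\big)=0&&(v\mid p,\ g_i\in G_{F_{\tilde v}}).\label{idord}
\end{align}
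\item Each $g\in G_{F'}$, acting on $H(N,Q)$, is annihilated by the characteristic polynomial at $g$ of $(\rr\circ T)\otimes\epsilon^w$.
\end{enumerate}
\end{prop}

\begin{proof}
The cohomology of a Galois covering whose group is a $p$-group is computed by a perfect complex over the group ring.
By (Q2), the reduction of the localized complex modulo the maximal ideal has cohomology in one degree.
So the localized complex is a free module, and its coinvariants are the cohomology of the base.
The rest of (1) is Hida's argument \cite{Hid}, \cite[\S2]{Ger}.
The part on which the $[K_vtK_v]$ are invertible does not depend on the lower triangular factor of $K_v$.
Modulo $p^m$ and at deep level, it depends on a coefficient system only through its extreme weight.

By (1), we may check (2) and (3) after tensoring with $\Qpbar$.
Let $\Pi=\boxplus\Pi_j$ contribute.
A discrete non-cuspidal $\Pi_j$ has two Satake parameters of ratio $\ell$ above $\ell$, so by (iii) all the $\Pi_j$ are cuspidal.
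Their regular algebraic twists are $\iota$-ordinary.
Indeed, the characters in the Jacquet module of $\Pi_{\tilde v}$ are shuffles of those of the $\Pi_{j,\tilde v}$, and the Newton polygon of each $\Pi_j$ lies above its Hodge polygon (compare \cite[\S2]{CT}).
Now (2) follows from local-global compatibility \cite[\S2.1]{BLGGT}, from \cite[Theorem 2.4]{Tho} and from Chebotarev's theorem.
Part (3) follows from (Q3) and Chebotarev's theorem.
\end{proof}

In particular $P_n$ acts on $\HH$. For a prime ideal $\mathfrak c$ we write $\kappa(\mathfrak c)$ for its residue field.

\begin{lemm}\label{multone}
For a suitable choice of the $f_v$, there is a prime $\mathfrak c$ of $P_n$, contained in the prime $x$, such that $0<\dim\HH\otimes_{P_n}\kappa(\mathfrak c)\leq\binom n2$.
\end{lemm}

\begin{proof}
Swan conductors away from $p$ are determined by $\bar\rho$, so the conductors of the cuspidal points of $\operatorname{Spec}P_n$ are bounded away from $p$.
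Hence $x$ lies on an irreducible closed set in which the cuspidal points of one fixed conductor $(f_v)$ are dense.
Let $\mathfrak c$ be its generic point.
The new vectors at $v\nmid p$ form a line, and so do the ordinary vectors at $v\mid p$.
By (Q1) and Proposition \ref{hida}, the fibre of $\HH$ at each of these cuspidal points is non-zero, of dimension at most $\binom n2$.
We conclude by semicontinuity.
\end{proof}

We fix these $f_v$ from now on.

\subsection{Complex conjugation on the Shimura variety}

\begin{prop}\label{dual}
There is a perfect $\Lambda_N[(\Z/p^N)^{n|Q|}]$-bilinear form on $H(N,Q)$ for which all the Hecke operators above are self-adjoint, and such that
\[ \langle gy,(cgc)y'\rangle=\epsilon(g)^{4-2n}\langle y,y'\rangle\qquad(g\in G_F). \]
\end{prop}

\begin{proof}
Let $\theta$ be the involution of $\mathbf G$ which conjugates the matrix entries.
It carries $X$ to $\bar X$, the set of maps $z\mapsto\xi(\bar z)$ for $\xi\in X$.
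The $c$-conjugate of the canonical model of $(\mathbf G,X)$ is the canonical model of $(\mathbf G,\bar X)$.
This is clear on complex points, and conjugating the reciprocity law at a special point replaces its cocharacter by the conjugate one.
So $\theta$ induces a $c$-semilinear automorphism $\Phi$ of the tower, with $\Phi g=\theta(g)\Phi$ for $g\in\mathbf G(\A_f)$; see \cite{MS,Tay,BG}.

At an inert place all self-dual lattices are conjugate.
At a split place $\theta$ is $g\mapsto\tp g^{-1}$ up to an inner automorphism.
After composing $\Phi$ with an element of $\mathbf G(\A_f)$, we may therefore assume that $\theta$ preserves $K_v$ at the inert places and is $g\mapsto d_v\tp g^{-1}d_v^{-1}$ at the split places.
In the four cases of the definition of $K$, we take $d_v$ to be
\[ \mathrm{Diag}(\varpi_v^{Ni})_i,\qquad\mathrm{Diag}(1,\dots,1,\varpi_v^{f_v}),\qquad\mathrm{Diag}(\varpi_v^{i})_i,\qquad1. \]
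Then $\theta(K)=K$, and $\theta$ inverts the diagonal matrices at split places.

For the Poincar\'e pairing $(\,,)$, the adjoint of $[KtK]$ is $[Kt^{-1}K]$.
So $[KtK]$ is self-adjoint for the form $(y,\Phi^*y')$ whenever $t$ is diagonal and supported at split places.
This form is therefore perfect on the torsion-free summand $H(N,Q)$.
It has the stated Galois equivariance because $\Phi$ is $c$-semilinear.
Finally, put $\langle y,y'\rangle=\sum_\gamma(y,\Phi^*\gamma y')\gamma^{-1}$, where $\gamma$ runs over the finite group of diamond operators.
\end{proof}

\section{Selmer groups and auxiliary primes}

\subsection{The Selmer groups of the point}

Let $W=\mathrm M_n(E)$, with $G_F$ acting through $\mathrm{Ad}\,\rho$ and $c$ acting by $Y\mapsto-\tp Y$.
The bracket and the form $\langle Y,Y'\rangle=\Tr(YY')$ are $G_{F^+}$-equivariant.
Write $W=W^+\oplus W^-$, where $W^+$ is block diagonal and $W^-=W_{12}\oplus W_{21}$ is off-diagonal.
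The module $W^-$ is induced from the $G_F$-module $W_{12}$, and also from $W_{21}$.
For cochains, $[\alpha\cup\beta]$ and $\langle\alpha\cup\beta\rangle$ denote the cup products formed with these two pairings.

If $(1+\varepsilon\alpha)\rho$ is a polarized deformation to $E[\varepsilon]/(\varepsilon^2)$, then $\alpha$ extends to a cocycle over $F^+$ with $\alpha(c)=0$.
This identifies first order polarized deformations with $H^1$ over $F^+$.

\begin{lemm}\label{flag}
Let $v\mid p$, and let $A$ be a complete Noetherian local $E$-algebra with residue field $E$.
Let $\rho_A$ and $\chi_i$ be lifts to $A$ of $\rho|_{G_{F_{\tilde v}}}$ and of the $\chi_{v,i}$.
Suppose that $(\rho_A(g_1)-\chi_1(g_1))\cdots(\rho_A(g_n)-\chi_n(g_n))=0$ for all $g_i$.
Then $\rho_A$ has a unique stable flag with successive quotients $\chi_1,\dots,\chi_n$.
It is defined over any complete local subalgebra over which $\rho_A$ is defined.
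\end{lemm}

\begin{proof}
By (ii) there is $y\in E[G_{F_{\tilde v}}]$ such that the $\chi_{v,i}(y)$ are distinct.
The eigenspaces $Ae_i$ of $\rho_A(y)$ for the eigenvalues $\chi_i(y)$ are free of rank one, and their sum is $A^n$.
Let $I_i$ be the kernel of $\chi_i$ in $A[G_{F_{\tilde v}}]$, and put $\mathrm{Fil}_i=I_{i+1}\cdots I_nA^n$.
Then $\mathrm{Fil}_0=0$, and the group acts on $\mathrm{Fil}_i/\mathrm{Fil}_{i-1}$ through $\chi_i$.
Hence $\mathrm{Fil}_i=\bigoplus_{j\leq i}Ae_j$.
This description gives the last assertion and the uniqueness.
\end{proof}

The lemma applies to $\rho$ itself, by \eqref{idord} and semisimplicity.
Let $\mathfrak b_v\subset W$ be the stabilizer of its flag, and $\mathfrak n_v$ the nilradical of $\mathfrak b_v$.
By uniqueness, the flag is a shuffle of flags of $\rho_1$ and $\rho_2$.
So $\mathfrak b_v=\mathfrak b_v^+\oplus\mathfrak b_v^-$, with summands of dimensions $\sum n_i(n_i+1)/2$ and $n_1n_2$.

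Call a Galois element $\sigma$ \emph{regular} if it fixes $F(\zeta_{p^\infty})$ and $\rho(\sigma)$ has distinct eigenvalues.
By (i), the regular elements contain a coset $\sigma_0G^\circ$, where $G^\circ$ is open in $G_{F(\zeta_{p^\infty})}$ and normal in $G_{F^+}$.
The map $\rho:E[G^\circ]\to W^+$ is surjective. Let $I$ be its kernel.

\begin{lemm}\label{detect}
Let $e\in\{0,1\}$, and let $\eta$ be a cocycle over $F^+$ with values in $W^+(e)$.
If $\Tr(\eta(\sigma)\rho(\sigma))=0$ for all regular $\sigma$, then $\eta$ is a coboundary.
\end{lemm}

\begin{proof}
The map $g\mapsto\eta(g)\rho(g)$ extends to a derivation $E[G^\circ]\to W^+$.
The image of $I$ is a two-sided ideal of $W^+$ which is orthogonal to the unit $\rho(\sigma_0)$, so it is zero.
The derivation thus factors through the semisimple algebra $W^+$, and it is inner.
So the class of $\eta$ comes from $H^1(G_{F^+}/G^\circ,W^+(e)^{G^\circ})$.
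The coefficients here are two copies of the non-trivial character $\delta_{F/F^+}\epsilon^e$, and the group is an extension of an abelian group by a finite one.
Hence this $H^1$ vanishes.
\end{proof}

Let $v$ be a place whose Frobenius is close enough to a regular element.
Then $v$ splits in $F$, and no ratio of Frobenius eigenvalues equals the norm of $v$, so $H^2(F_{\tilde v},W)=0$.
By Lemma \ref{detect} with $e=0$, we can add finitely many such places to $S$ and obtain a set $\Sigma$ such that
\begin{equation}\label{sha}
H^1(G,W^+)\to\prod_{v\in\Sigma}H^1(F_{\tilde v},W^+)\ \text{ is injective, where } G=G_{F^+,\Sigma}.
\end{equation}

For $v\mid p$, let $L_v$ be the image of $H^1(F_{\tilde v},\mathfrak b_v)$ in $H^1(F_{\tilde v},W)$.
It consists of the deformations to which the flag lifts, and its orthogonal is the image of $H^1(F_{\tilde v},\mathfrak n_v(1))$.
For the other $v\in\Sigma$, let $L_v$ be the whole of $H^1$.
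These conditions define Selmer groups $\Sel^\pm\subset H^1(G,W^\pm)$ and dual Selmer groups $\Sel^\pm_*\subset H^1(G,W^\pm(1))$.

We compute their Euler characteristics.
By (ii), $H^0(W/\mathfrak b_v)=H^2(\mathfrak b_v)=0$ for $v\mid p$.
So $\dim L_v^\pm-h^0(F_{\tilde v},W^\pm)$ equals $[F_{\tilde v}:\Q_p]\dim\mathfrak b_v^\pm$ for $v\mid p$, and it is zero for the other $v\in\Sigma$.
Any complex conjugation acts on $W$ by $Y\mapsto-A\,\tp YA^{-1}$, with $A$ symmetric and block diagonal.
Its fixed spaces in $W^+$ and $W^-$ have dimensions $\sum n_i(n_i-1)/2$ and $n_1n_2$.
Neither $W$ nor $W(1)$ has $G$-invariants.
The Greenberg--Wiles formula now gives
\begin{equation}\label{GW}
\dim\Sel^+-\dim\Sel^+_*=nd,\qquad\dim\Sel^-=\dim\Sel^-_*=:h.
\end{equation}

Choose cocycles $\gamma_1,\dots,\gamma_h$ and $\gamma'_1,\dots,\gamma'_h$ representing bases of $\Sel^-$ and $\Sel^-_*$.
The class of $[\gamma_k\cup\gamma'_l]$ in $H^2(G,W^+(1))$ is trivial at every $v\in\Sigma$.
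For $v\nmid p$ this is because $\gamma'_l$ is trivial at $v$.
For $v\mid p$ the class comes from $H^2(F_{\tilde v},\mathfrak n_v(1))$, which vanishes by (ii).
By \eqref{sha} and Poitou--Tate duality, there are continuous cochains $\eta_{kl}:G\to W^+(1)$ with
\[ d\eta_{kl}=[\gamma_k\cup\gamma'_l]. \]

\subsection{Choice of the Frobenius elements}

Taylor--Wiles primes are usually chosen to detect cocycles in $W^+(1)$. Ours have to detect the cochains $\eta_{kl}$ as well.
Let $\mathcal E$ be the space of pairs $(\theta,\eta)$, where $\theta\in\mathrm M_h(E)$ and $\eta:G\to W^+(1)$ is a continuous cochain, taken modulo coboundaries, such that $d\eta=\sum\theta_{kl}[\gamma_k\cup\gamma'_l]$.
It is an extension of $\mathrm M_h(E)$ by $H^1(G,W^+(1))$, so it has finite dimension.

Let $\sigma$ be regular.
Then $\mathfrak t_\sigma=W^\sigma$ is a Cartan subalgebra contained in $W^+$, and $\sigma-1$ is invertible on $W^-$.
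Write $\gamma'_l(\sigma)=(\sigma-1)u'_l$.
On the closed group generated by $\sigma$ we have $\gamma'_l=du'_l$, so $\eta+\sum\theta_{kl}[\gamma_k\cup u'_l]$ is a cocycle there.
Let $\lambda_\sigma(\theta,\eta)\in\mathfrak t_\sigma$ be the orthogonal projection of its value at $\sigma$.

\begin{prop}\label{generic}
The linear maps $\lambda_\sigma:\mathcal E\to\mathfrak t_\sigma$, for $\sigma$ regular, have zero common kernel.
\end{prop}

\begin{proof}
Let $(\theta,\eta)$ be in the common kernel.
For $g$ fixing $F(\zeta_{p^\infty})$, put
\[ C_k(g)=\gamma_k(g)\rho(g),\quad C'_l(g)=\gamma'_l(g)\rho(g),\quad\beta(g)=\Big(\eta(g)-\sum\theta_{kl}\gamma'_l(g)\gamma_k(g)\Big)\rho(g), \]
and extend these maps linearly to the group algebra.
The $C_k$ and $C'_l$ are derivations. The equation for $d\eta$ becomes
\begin{equation}\label{leibniz}
\beta(yy')=\beta(y)\rho(y')+\rho(y)\beta(y')-\sum\theta_{kl}\big(C_k(y)C'_l(y')+C'_l(y)C_k(y')\big).
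\end{equation}
For $\sigma$ regular we have $\sigma u'_l-\sigma^2u'_l=-\sigma\gamma'_l(\sigma)$, and therefore
\[ \Tr\big([\gamma_k(\sigma),\sigma u'_l]\rho(\sigma)\big)=\Tr\big(\gamma_k(\sigma)(\sigma u'_l-\sigma^2u'_l)\rho(\sigma)\big)=-\Tr\big(\gamma'_l(\sigma)\gamma_k(\sigma)\rho(\sigma)\big). \]
Since $\rho(\sigma)\in\mathfrak t_\sigma$, this shows that $\Tr\beta(\sigma)=\langle\lambda_\sigma(\theta,\eta),\rho(\sigma)\rangle=0$.
So $\Tr\beta$ vanishes on $\sigma_0E[G^\circ]$.
Applying \eqref{leibniz} to $\sigma_0y$ and $y'$, we get
\begin{equation}\label{quad}
\sum\theta_{kl}\Tr\Big(\rho(\sigma_0)\big(C_k(y)C'_l(y')+C'_l(y)C_k(y')\big)\Big)=0\qquad(y,y'\in I).
\end{equation}

We claim that $(C_k,C'_l)_{k,l}:I\to(W^-)^{2h}$ is surjective.
Its image is a $W^+$-bimodule, and $W_{12}$, $W_{21}$ are non-isomorphic absolutely simple bimodules.
If the image were proper, a non-trivial linear combination of the $2h$ derivations would have zero component on $I$ in one of the two blocks, say in $W_{12}$.
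That component would be an inner derivation.
The $2h$ classes defined by the $\gamma_k$ and $\gamma'_l$ in $H^1(G^\circ,W_{12})$ would then be linearly dependent.

Now $W_{12}^{G^\circ}=0$. By Shapiro's lemma and inflation-restriction, the classes of the $\gamma_k$ are independent in $H^1(G^\circ,W_{12})$, and so are those of the $\gamma'_l$.
Moreover $G_F$ acts trivially on the former and through $\epsilon^{-1}$ on the latter.
This proves the claim.

The claim and \eqref{quad} give $\theta=0$. Then $\eta$ is a coboundary by Lemma \ref{detect}.
\end{proof}

We fix regular elements $\sigma_1,\dots,\sigma_s$, with $s\geq2$, such that $(\lambda_j)=(\lambda_{\sigma_j})$ embeds $\mathcal E$ in $\bigoplus\mathfrak t_{\sigma_j}$.
Put $D=n(d+s)$.

\subsection{The patched Galois group}

For each $N\geq b$, choose a set $Q_N=\{q_{1,N},\dots,q_{s,N}\}$ of split places, outside $\Sigma$ and not above $\ell$, of norm $\equiv1\bmod p^N$.
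We choose them with Frobenius elements $\varphi_{j,N}$ whose images in $G$ tend to $\sigma_j$.
Let $\tau_{j,N}$ be an inertia element at $q_{j,N}$ which maps to a fixed generator of $\Z_p(1)$.
Fix a non-principal ultrafilter on the set of $N$. Limits, and the words ``most $N$'', refer to it.

Let $L$ be the extension of $F(\zeta_p)$ cut out by $\bar\rho$.
Let $G_N$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $L$ unramified outside $\Sigma\cup Q_N$, and define $G_0$ in the same way with $\Sigma$ alone.
For our coefficients, inflation from $G_0$ to $G$ is bijective on $H^1$ and injective on $H^2$.
So we may take the cochains $\gamma_k,\gamma'_l,\eta_{kl}$ on $G_0$.

The number of generators of $G_N$ is bounded, because $|Q_N|=s$.
By Gasch\"utz's lemma there are a free profinite group $\mathfrak F$ of finite rank and surjections $\mathfrak F\to G_N$ lifting a fixed surjection $\mathfrak F\to G_0$.
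Let $\Gamma$ be the quotient of $\mathfrak F$ by the closure of the set of limits $\lim k_N$, with $k_N\in\ker(\mathfrak F\to G_N)$.
By compactness, every finite quotient of $\Gamma$ is a quotient of $G_N$ for most $N$.

Lifting to $\mathfrak F$ and taking the limit defines a surjection $\prod_NG_N\to\Gamma$.
It provides elements $c,\varphi_j,\tau_j$ of $\Gamma$, and homomorphisms $G_{F_{\tilde v}}\to\Gamma$ for $v\in\Sigma$.
The latter are continuous, because $G_{F_{\tilde v}}$ has finitely many continuous homomorphisms to any finite group.
Looking at finite quotients, we see that $\varphi_j$ and $\tau_j$ commute, and that the kernel of $\Gamma\to G_0$ is the closed normal subgroup generated by the $\tau_j$.
The image of $\varphi_j$ in $G_0$ is $\sigma_j$.

We write $\Gamma'$ and $\mathfrak F'$ for the subgroups of index two which fix $F$.
Let $\Sel^\pm_\Gamma\subset H^1(\Gamma,W^\pm)$ be defined by the conditions $L_v$ for $v\in\Sigma$.

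\begin{lemm}\label{PT}
\begin{enumerate}
\item For a continuous $2$-cocycle $\omega$ of $\Gamma$ with values in $E(1)$,
\[ \sum_j\big(\omega(\tau_j,\varphi_j)-\omega(\varphi_j,\tau_j)\big)=\pm\sum_{v\in\Sigma}\inv_v(\omega), \]
where the sign is universal.
\item We have $\Sel^-_\Gamma=\Sel^-$ and $\dim\Sel^+_\Gamma\leq D$.
\item There are linearly independent classes $\alpha_{kl}\in\Sel^+_\Gamma$, for $1\leq k,l\leq h$, which are trivial at all $v\in\Sigma$ and satisfy
\[ \sum_j\langle\alpha_{kl}(\tau_j),\lambda_j(\theta,\eta)\rangle=\theta_{kl}\qquad\text{for all }(\theta,\eta)\in\mathcal E. \]
\end{enumerate}
\end{lemm}

\begin{proof}
(1) We may assume that $\omega$ is integral.
Modulo $p^m$ it comes from a finite quotient of $\Gamma$, hence from $G_N$ for most $N$.
For large $N$ the relation of tame inertia at $q_{j,N}$ becomes a commutator in the finite extension defined by $\omega$.
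So the local invariant at $q_{j,N}$ is the $j$-th term on the left, up to sign.
The sum of all the local invariants is zero, and the real places contribute nothing because $p$ is odd.

(2) A cocycle $\alpha$ of $\Gamma$ in $W$ has $\alpha(\tau_j)\in\mathfrak t_{\sigma_j}\subset W^+$, and it comes from $G_0$ if these values vanish.
This gives the first assertion.
Now let $\alpha\in\Sel^+_\Gamma$ and $\eta\in\Sel^+_*$.
Part (1), applied to $\langle\alpha\cup\eta\rangle$, gives $\sum_j\langle\alpha(\tau_j),\lambda_j(0,\eta)\rangle=0$.
Hence $\dim\Sel^+_\Gamma\leq\dim\Sel^++ns-\dim\Sel^+_*$, which equals $D$ by \eqref{GW}.

(3) Choose $Y=(Y_j)\in\bigoplus\mathfrak t_{\sigma_j}$ inducing the linear form $\theta_{kl}$ on $\mathcal E$.
It is orthogonal to $H^1(G,W^+(1))$.
Let $\mathcal W\subset W^+$ be a stable lattice containing the $Y_j$, and let $p^e$ kill the torsion of $H^2(G,\mathcal W^\vee(1))$.
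Then $p^eY$ is orthogonal to $H^1(G,\mathcal W^\vee(1)/p^m)$ for every $m$.

For $N$ large in terms of $m$, Poitou--Tate duality therefore gives a cocycle of $G_N$ in $\mathcal W/p^m$ which is trivial at $\Sigma$ and takes the value $p^eY_j$ at $\tau_{j,N}$.
Pull these cocycles back to $\mathfrak F$, take their limit in $N$, and then use compactness to let $m$ tend to infinity.
Dividing by $p^e$, we obtain $\alpha_{kl}$.
The displayed formula shows that these classes are independent.
\end{proof}

\section{The patched eigenvariety near a reducible point}

\subsection{The patched module}

Let $P$ be the analogue of $P_n$ for pseudocharacters of $\mathfrak F'$.
It is a Noetherian $\Lambda$-algebra \cite{Che}, and it surjects onto $P_n$.
It acts on $H_N=H(N,Q_N)$ by means of $\mathfrak F\to G_N$. Put
\[ \Lambda_\infty=\Lambda[[t_{j,i}]],\qquad P_\infty=P[[t_{j,i}]][X_{j,i}]\qquad(1\leq j\leq s,\ 1\leq i\leq n). \]
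We let $1+t_{j,i}$ and $X_{j,i}$ act on $H_N$ as the values of $\chi_{q_{j,N},i}$ at $\tau_{j,N}$ and $\varphi_{j,N}$.

For an open ideal $\mathfrak a\subset\Lambda_\infty$, the ultraproduct of the $H_N/\mathfrak a$ is free over $\Lambda_\infty/\mathfrak a$.
Let $\Mcal$ be the inverse limit of these ultraproducts.
It is the completion of a free $\Lambda_\infty$-module, possibly of infinite rank, so it is flat.
It has commuting actions of $P_\infty$ and of the group $\mathbb G=\prod_NG_{F'}$, and it inherits a pairing from Proposition \ref{dual}.
The image of $\mathbb G$ in $\Gamma'$ has finite index.

Let $\mathfrak s$ be the kernel of the map $\Lambda_\infty\to\Ocal$ given by the weight of $x$ and by $t=0$.
The completed local ring $\widehat\Lambda$ at $\mathfrak s$ is a power series ring over $E$ in $D$ variables.
An ordering of the eigenvalues of each $\rho(\sigma_j)$ gives values for the $X_{j,i}$, and so extends $x$ to a point $x_\infty$ of $P_\infty$ with $t=0$. Put
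\[ M_k=(\Mcal/\mathfrak s^k\Mcal)_{x_\infty},\qquad M=\varprojlim_kM_k. \]
Let $\TT$ be the $\widehat\Lambda$-subalgebra of $\mathrm{End}(M)$ generated by $P_\infty$.

\begin{prop}\label{patch}
For a suitable choice of the orderings, the following hold.
\begin{enumerate}
\item The module $M$ is non-zero and finite free over $\widehat\Lambda$, and the pairing on $M$ is perfect.
\item The $\TT$-module $M/(t)M$ is generated by the image of a $P$-linear map from $\HH$. The fibre of $M$ at some prime of $\TT$ has dimension at most $\binom n2$.
\item If $f_N\in P$ tends to $f$, then the operator $(f_N)_N$ acts on $M$ as $f$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{hida}, the module $\Mcal_0=\Mcal/(t)\Mcal$ is patched from cohomology of Iwahori level at $Q_N$.
Restriction and trace give $P$-linear maps $\mathrm{res}:\HH\to\Mcal_0$ and $\mathrm{tr}:\Mcal_0\to\HH$, with $\mathrm{tr}\circ\mathrm{res}=(n!)^s$.

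Modulo $p^N$, the Iwahori--Hecke algebra at $q_{j,N}$ is the group algebra of $\Z^n\rtimes S_n$, and the $X_i=X_{j,i}$ are the basis of $\Z^n$.
Write $\prod_{i\neq i'}(X_i\otimes1-1\otimes X_{i'})=\sum_ra_r\otimes b_r$. Then
\[ \sum_ra_r\Big(\sum_{\varsigma\in S_n}\varsigma\Big)b_r=\sum_{\varsigma}\prod_{i\neq i'}(X_i-X_{\varsigma(i')})\,\varsigma=\prod_{i\neq i'}(X_i-X_{i'}). \]
Here $\sum\varsigma$ acts as trace followed by restriction.
Put $\Delta=\prod_j\prod_{i\neq i'}(X_{j,i}-X_{j,i'})$ and $\HH'=P_\infty\cdot\mathrm{res}(\HH)$.
We have shown that $\Delta\Mcal_0\subset\HH'$ (compare \cite[\S3]{NT}).

On $\mathrm{res}(\HH)$, and hence on $\HH'$, the polynomial $\prod_i(Y-X_{j,i})$ is the characteristic polynomial of $T$ at $\sigma_j$, by \eqref{idsum}.
So $\HH'$ is finite over $\Lambda$, and it contains $\HH$ as a $P$-direct summand.
Choose a prime in the support of $\HH'$ above the prime $\mathfrak c$ of Lemma \ref{multone}.
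By going up, it is contained in a prime above $x$.
That prime is a point $x_\infty$, and we use the corresponding orderings.
Since $\Delta(x_\infty)\neq0$, the module $M/(t)M$ is the completion of $\HH'$ at $x_\infty$.
This proves (2), and shows that $M\neq0$.

Put $V_k=(\Mcal/\mathfrak s^k\Mcal)[1/p]$.
The operator $\Delta$ has finite rank on $V_1$.
By d\'evissage, $V_k$ is the direct sum of a space on which $\Delta$ is nilpotent and a finite-dimensional space on which $\Delta$ is invertible.
Hence $M_k$ is a finite-dimensional direct summand of $V_k$, cut out by an element of $P_\infty[1/p]$.
It is therefore free over $\widehat\Lambda/\mathfrak s^k$, and $M_{k+1}/\mathfrak s^k=M_k$.
The pairing on $V_1$ is non-degenerate, because its reduction is an ultraproduct of perfect pairings.
The projector onto $M_1$ is self-adjoint, so the pairing on $M_1$ is perfect.
This proves (1).

For (3), let $M_k^0=M_k\cap(\Mcal/\mathfrak s^k\Mcal)$, a finite $\Ocal$-module.
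The annihilator of $M_k^0/p^m$ in $P$ is an open ideal $(y_1,\dots,y_r)$.
For most $N$ we can write $f_N-f=\sum_ia_{i,N}y_i$.
Each operator $(a_{i,N})_N$ preserves $\Mcal$, so $(f_N-f)_N$ maps $M_k^0$ into $p^m(\Mcal/\mathfrak s^k\Mcal)$.
This holds for every $m$, which proves (3).
\end{proof}

Thus $\TT$ is a finite torsion-free local $\widehat\Lambda$-algebra with residue field $E$.
Its associated primes are minimal and have dimension $D$.
Let $\mathfrak m$ be its maximal ideal.

By part (3), the universal pseudocharacter induces $T:\Gamma'\to\TT$, and it satisfies \eqref{idpol}, \eqref{idsum} for $v\mid p$, and \eqref{idord}.
For the same reason
\begin{equation}\label{idTW}
T(\varphi_j^m\tau_j^{m'})=\sum_iX_{j,i}^m(1+t_{j,i})^{m'}\qquad(m,m'\geq0),
\end{equation}
and Proposition \ref{hida}(3) holds for the action of $\mathbb G$ on $M$.

\subsection{The Galois representation on the patched eigenvariety}

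\begin{lemm}\label{gma}
There are a $\Z/2$-graded commutative ring $\widetilde\TT=\TT\oplus\Bcal$, finite over $\TT$ and local, and a polarized lift $\tilde\rho:\Gamma'\to\GL_n(\widetilde\TT)$ of $\rho$ with trace $T$, with the following properties.
The $\TT$-span of $\tilde\rho(\Gamma')$ consists of all matrices with diagonal blocks in $\TT$ and off-diagonal blocks in $\Bcal$.
For $v\mid p$, the representation $\tilde\rho$ has a flag as in Lemma \ref{flag}.
\end{lemm}

\begin{proof}
Let $\mathcal A=\TT[\Gamma']/\ker T$.
It is finite over $\TT$, and $\Gamma'$ maps continuously to each $\mathcal A/\mathfrak m^k\mathcal A$, because the Cayley--Hamilton quotient of $P[[\mathfrak F']]$ is finite over $P$ \cite[Proposition 3.6]{WE}.
By \cite[Theorem 1.4.4]{BC}, $\mathcal A$ is a generalized matrix algebra with diagonal blocks $\mathrm M_{n_i}(\TT)$.
By \eqref{idpol}, the map $g\mapsto\epsilon(g)^{1-n}(cgc)^{-1}$ defines an anti-involution $*$ of $\mathcal A$, which preserves $T$ and lifts transposition.

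We choose matrix units $E_{ab}$ in the two diagonal blocks with $E_{ab}^*=E_{ba}$.
To do so, lift the $E_{aa}$ to $*$-invariant orthogonal idempotents \cite[\S1.8]{BC}.
Then rescale lifts of the $E_{a1}$ by square roots of units so that $E_{a1}^*E_{a1}=E_{11}$, and do the same in the second block.

Put $\Bcal=E_{11}\mathcal AE_{nn}$, and $y\cdot y'=T(yy'^*)\in\mathfrak m$ for $y,y'\in\Bcal$.
This product is commutative.
It is associative because $(y\cdot y')y''=yy'^*y''=(y'\cdot y'')y$.
For $g\in\mathcal A$, let the $(a,b)$ entry of $\tilde\rho(g)$ be $T(E_{ba}g)$ if $a$ and $b$ are in the same block.
Let it be $E_{1a}gE_{bn}$ if $a\leq n_1<b$, and $(E_{na}gE_{b1})^*$ if $b\leq n_1<a$.
This defines an algebra homomorphism with the stated image, and it transforms $*$ into transposition.
Finally, \eqref{idord} says that the product occurring in Lemma \ref{flag} is zero in $\mathcal A$.
\end{proof}

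\subsection{Equations}

\begin{prop}\label{equations}
There is a surjection of $\Z/2$-graded rings
\[ R=E[[y_1,\dots,y_{D-h^2},\ B_{kl},\ z_k]]\Big/\Big(\sum_kB_{kl}z_k:\ 1\leq l\leq h\Big)\longrightarrow\widetilde\TT, \]
where $1\leq k,l\leq h$, the $z_k$ are odd, and the other variables are even.
\end{prop}

\begin{proof}
The representation $\tilde\rho$ defines linear maps
\[ \big(\mathfrak m/(\mathfrak m^2+\Bcal^2)\big)^\vee\to\Sel^+_\Gamma,\qquad(\Bcal/\mathfrak m\Bcal)^\vee\to\Sel^-_\Gamma=\Sel^-. \]
Both are injective.
Along a vector in the kernel of the first, $T$ is constant.
Then so are the $\chi_{v,i}$, the $X_{j,i}$ and the $t_{j,i}$, by \eqref{idsum}, \eqref{idTW} and the independence of distinct characters. So the vector is zero.
A vector in the kernel of the second defines an inner derivation $\mathcal A\to W^-$, and such a derivation vanishes on $\Bcal\subset\ker\rho$.

Complete the $\alpha_{kl}$ of Lemma \ref{PT} to a basis of $\Sel^+_\Gamma$.
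The dual basis gives elements $\xi_{kl}$ and $y_i$ of $\mathfrak m$, and there are at most $D-h^2$ of the $y_i$.
The basis $(\gamma_k)$ gives elements $z_k\in\Bcal$ in the same way.
By injectivity, the $z_k$ generate the $\TT$-module $\Bcal$, and the $\xi_{kl},y_i,z_k$ generate the maximal ideal of $\widetilde\TT$.
Let $\mathfrak j=\mathfrak m^2+\Bcal^2+(y_i)_i\subset\TT$. We claim that
\begin{equation}\label{claim}
\sum_k\xi_{kl}z_k\in\mathfrak j\Bcal\qquad\text{for every } l.
\end{equation}
If so, we can modify the $\xi_{kl}$ by elements of $\mathfrak j$ so that these sums vanish.
The modified elements, with the $y_i$ and $z_k$, still generate the maximal ideal, and the proposition follows.

Put $A=\TT/\mathfrak j$ and $\bar\Bcal=\Bcal/\mathfrak j\Bcal$.
Over $A\oplus\bar\Bcal$ we can write $\tilde\rho=(1+\tilde\gamma)(1+\alpha)\rho$, where $\alpha$ has values in $W^+\otimes\mathfrak m_A$ and $\tilde\gamma$ has values in $W^-\otimes\bar\Bcal$.
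Using the polarization, extend both to $\Gamma$ with value $0$ at $c$.
Then $\alpha$ is a cocycle with class $\sum\alpha_{kl}\xi_{kl}$, and $\tilde\gamma$ is a cocycle for the action twisted by $\alpha$.
The latter means that $d\tilde\gamma=-[\alpha\cup\tilde\gamma]$.
After changing $\tilde\gamma$ by a twisted coboundary, we have
\[ \tilde\gamma=\sum_k\gamma_kz_k+\nu,\qquad d\nu=-\sum_k[\alpha\cup\gamma_k]z_k, \]
where $\nu$ has values in $W^-\otimes\mathfrak m_A\bar\Bcal$.
Fix $l$, and consider
\[ \omega=\langle\nu\cup\gamma'_l\rangle-\sum_k\langle\alpha\cup\eta_{kl}\rangle z_k. \]
Since $\langle[\alpha\cup\gamma_k]\cup\gamma'_l\rangle=\langle\alpha\cup[\gamma_k\cup\gamma'_l]\rangle$, this is a $2$-cocycle with values in $E(1)\otimes\bar\Bcal$.
We compute its local terms in Lemma \ref{PT}(1).

At $v\in\Sigma$ we have $\alpha=du$ for some $u\in W^+\otimes\mathfrak m_A$.
Conjugation by $1+u$ turns the local representation into $(1+\tilde\gamma+[u,\tilde\gamma])\rho$, which is defined over $E\oplus\bar\Bcal$.
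So $\nu'=\nu+\sum_k[u\cup\gamma_k]z_k$ is a cocycle, and its class lies in $L_v\otimes\bar\Bcal$; for $v\mid p$ this uses Lemma \ref{flag}.
On $G_{F_{\tilde v}}$ we find
\[ \omega=\langle\nu'\cup\gamma'_l\rangle-d\Big(\sum_k\langle u\cup\eta_{kl}\rangle z_k\Big). \]
As $\gamma'_l$ is orthogonal to $L_v$, we get $\inv_v(\omega)=0$.

On the closed group generated by $\varphi_j$ and $\tau_j$ we have $\gamma'_l=du'_l$.
So $\langle\nu\cup\gamma'_l\rangle$ is cohomologous there to $\langle d\nu\cup u'_l\rangle$, and $\omega$ is cohomologous to
\[ -\sum_k\big\langle\alpha\cup(\eta_{kl}+[\gamma_k\cup u'_l])\big\rangle z_k. \]
The cocycle $\eta_{kl}+[\gamma_k\cup u'_l]$ vanishes at $\tau_j$.
If $e_{kl}$ denotes the elementary matrix, it follows that
\[ \omega(\tau_j,\varphi_j)-\omega(\varphi_j,\tau_j)=-\sum_k\langle\alpha(\tau_j),\lambda_j(e_{kl},\eta_{kl})\rangle z_k. \]
By Lemma \ref{PT}(3), the sum of these terms over $j$ is $-\sum_k\xi_{kl}z_k$.
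By Lemma \ref{PT}(1), it vanishes in $\bar\Bcal$.
This proves \eqref{claim}.
\end{proof}

\section{Reducible points are endoscopic}

\subsection{The reducible component is automorphic}

\begin{prop}\label{key}
The ring $\TT/\Bcal^2$ has dimension $D$.
\end{prop}

\begin{proof}
Suppose not. Then $h\geq1$. We reach a contradiction in four steps.

\emph{Step 1: a discrete valuation ring.}
The affine variety defined by the equations $\sum_kB_{kl}z_k=0$ has two irreducible components, both of dimension $h^2$.
One is $z=0$.
The other is the closure of the locus $z\neq0$, which is a vector bundle over $\A^h\setminus\{0\}$.
The second component contains the irreducible variety $\{z=0,\ \det B=0\}$.
All three varieties are cones, so they stay irreducible after completion at the origin.
Let $\mathfrak p\subset\tilde{\mathfrak q}=(z,\det B)$ be the primes of $R$ attached to the last two.

By assumption, no minimal prime of $\TT$ contains $\Bcal^2$.
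These primes have dimension $D$, so $\TT$ has a single minimal prime, and it comes from $\mathfrak p$.
In particular $\tilde{\mathfrak q}$ defines a prime $\mathfrak q=(z_kz_l,\det B)$ of $\TT$, of height one.
Also $u=z_h^2$ is not a zero divisor in $\TT$.

In $\TT_{\mathfrak q}$, the leading minor of $B$ of size $h-1$ is a unit.
By Cramer's rule, every $z_k$ is a $\TT_{\mathfrak q}$-multiple of $z_h$, and $\det B\cdot u=0$.
So $\det B=0$ in $\TT_{\mathfrak q}$, and $\Vcal=\TT_{\mathfrak q}$ is a discrete valuation ring with uniformizer $u$.
From now on write $z=z_h$. Then $\widetilde\TT_{\mathfrak q}$ is the ramified quadratic extension $\Vcal'=\Vcal\oplus\Vcal z$.
Let $\mathbb K\subset\mathbb K'$ be the fields of fractions.

\emph{Step 2: the monodromy groups.}
By \eqref{idTW}, the eigenvalues of $\tilde\rho(\tau_j)$ are the $1+t_{j,i}$.
The prime $\mathfrak q\cap\widehat\Lambda$ has height one.
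So it cannot contain both a non-zero series in the $t_{1,i}$ and a non-zero series in the $t_{2,i}$.
Hence, for $j=1$ or $j=2$, these eigenvalues are multiplicatively independent modulo $\mathfrak q$.
The Zariski closure of the image of $\Gamma'$ thus contains a maximal torus of $\GL_n$, both over $\Vcal'/z$ and over $\mathbb K'$.

By (i) and Nakayama's lemma, every subgroup of finite index in $\Gamma'$ spans $\mathrm M_{n_1}\times\mathrm M_{n_2}$ over $\Vcal'/z$.
So the closure over $\Vcal'/z$ is $\GL_{n_1}\times\GL_{n_2}$.

Over $\mathbb K'$, the representation $\tilde\rho$ is absolutely irreducible by Lemma \ref{gma}.
The identity component of its closure is therefore a Levi subgroup, whose blocks are permuted transitively.
If there were several blocks, some element would fix none of them, and $T$ would vanish on a coset of a subgroup of finite index.
This is impossible, because such a coset is Zariski dense in $\GL_{n_1}\times\GL_{n_2}$ modulo $z$.
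So the closure over $\mathbb K'$ is $\GL_n$.
Both closures are connected, so they do not change when $\Gamma'$ is replaced by $\mathbb G$.

\emph{Step 3: a self-dual lattice.}
Let $\mathcal L=M_{\mathfrak q}\otimes\epsilon^{-w}$.
It is a non-zero free $\Vcal$-module with an action of $\mathbb G$.
Its rank is at most $\binom n2$, by Proposition \ref{patch}(2) and semicontinuity on the irreducible scheme $\operatorname{Spec}\TT$.
Each $g\in\mathbb G$ is annihilated on $\mathcal L$ by the characteristic polynomial of $\rr(\tilde\rho(g))$.

We identify $\mathcal L$ by an argument in the spirit of \cite{BLR}.
Let $\mathcal L_0$ be an irreducible constituent of $\mathcal L\otimes\overline{\mathbb K}$, and consider the Zariski closure of $\mathbb G$ in $\GL_n\times\GL(\mathcal L_0)$.
The kernel of its projection onto $\GL_n$ is a normal subgroup acting unipotently on $\mathcal L_0$, so it is trivial.
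Thus $\mathcal L_0$ is an irreducible algebraic representation of $\GL_n$ whose weights are weights of $\rr$.
These form one Weyl orbit, so $\mathcal L_0\simeq\rr$.
By the bound on the rank, $\mathcal L\otimes\overline{\mathbb K}\simeq\rr\circ\tilde\rho$.

Write the standard lattice of $\rr$ over $\Z$ as $U^+\oplus U^-$.
Here $U^-$ is spanned by the basis vectors $e_a\wedge e_b$ (or their duals) with $a,b$ in different blocks, and $U^+$ is spanned by the others.
Both are non-zero because $n\geq3$.
The representation $\tilde\rho$ preserves $\mathbb K^{n_1}\oplus z\mathbb K^{n_2}$.
So $\rr\circ\tilde\rho$ has the $\mathbb K$-form $\mathbb KU^+\oplus z\mathbb KU^-$, and we may view $\mathcal L$ as a lattice in this form.

The standard symmetric form $(\,,)$ on $\rr$ is $\mathbb K$-valued on this space.
Since $\tilde\rho$ is polarized, it satisfies $(gy,cgc\,y')=\epsilon(g)^{\pm2(1-n)}(y,y')$.

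By Proposition \ref{patch}(1), we have $M\simeq\Hom_\TT(M,\Omega)$, where $\Omega=\Hom_{\widehat\Lambda}(\TT,\widehat\Lambda)$.
The $\Vcal$-module $\Omega_{\mathfrak q}$ is torsion-free of rank one, hence free.
So $\mathcal L$ carries a perfect $\Vcal$-bilinear form, which is equivariant in the same sense for some power of $\epsilon$.
Comparing determinants shows that the two powers of $\epsilon$ agree.
By Schur's lemma, this form is a $\mathbb K^\times$-multiple of $(\,,)$, say $u^m(\,,)$ up to a unit.
Therefore $\mathcal L'=z^m\Vcal'\mathcal L$ is a $\mathbb G$-stable $\Vcal'$-lattice which is self-dual for $(\,,)$.

\emph{Step 4: the contradiction.}
The lattice $\mathcal U=\Vcal'U^+\oplus\Vcal'U^-$ is also stable and self-dual.
Up to duality, $\mathcal U/z$ is the orthogonal sum of the exterior squares and the tensor product of the standard representations of $\GL_{n_1}$ and $\GL_{n_2}$.
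By Step 2, the non-zero summands are irreducible and pairwise non-isomorphic under $\mathbb G$.
So every stable subspace of $\mathcal U/z$ is non-degenerate.

Let $k\geq0$ be minimal such that $z^k\mathcal L'\subset\mathcal U$.
If $k\geq1$, the image of $z^k\mathcal L'$ in $\mathcal U/z$ is non-zero, stable and totally isotropic, which is impossible.
So $\mathcal L'\subset\mathcal U$, and $\mathcal L'=\mathcal U$ by self-duality.

It follows that $\mathcal U$ is spanned over $\Vcal'$ by its intersection with $z^m(\mathbb KU^+\oplus z\mathbb KU^-)$.
But this intersection is $\Vcal U^+\oplus z\Vcal U^-$ if $m$ is even, and $z\Vcal U^+\oplus\Vcal U^-$ if $m$ is odd.
Neither spans $\mathcal U$.
\end{proof}

\subsection{Twisting one summand}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $R^{\mathrm{split}}$ be the universal ring for pairs of polarized deformations of $\rho_1$ and $\rho_2$, as representations of $\Gamma'$, to which the flags at $p$ lift.
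It exists because the $\rho_i$ are irreducible and the lifted flags are unique.
Its tangent space is $\Sel^+_\Gamma$, which has dimension at most $D$.
The diagonal blocks of $\tilde\rho$ define a map $R^{\mathrm{split}}\to\TT/\Bcal^2$.
It is surjective by the first paragraph of the proof of Proposition \ref{equations}.
By Proposition \ref{key} it is an isomorphism.

The quotient $R_0=R^{\mathrm{split}}/(t)$ classifies the pairs on which the $\tau_j$ act trivially, that is, those which come from $G_{F,\Sigma}$.
It is finite over $\widehat\Lambda/(t)$, and its dimension is at least $nd$.
Let $\mathfrak a$ be the annihilator of $\HH$ in $P$.
By Proposition \ref{patch}(2), $\mathfrak a$ kills $M/(t)M$, so its image in $\TT$ lies in the radical of $(t)$.
We obtain the following.
\begin{itemize}
\item[$(\ast)$] For every homomorphism from $R_0$ to a reduced ring, the induced map from $P$ kills $\mathfrak a$.
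\end{itemize}

Let $A$ be a quotient of $R_0$ which is a domain of dimension $nd$. It contains $\Lambda$.
Let $\rho_{1,A}$ and $\rho_{2,A}$ be the corresponding deformations, and let $T_1,T_2$ be their traces.
Let $A_0\subset A$ be the $P/\mathfrak a$-algebra generated by the values of $T_1$.

These values are integral over $P/\mathfrak a$, being sums of eigenvalues.
The decomposition $T=T_1+T_2$ into irreducible traces is defined over a finite extension of the field of fractions of the image of $P$.
So $T_1(g)=T(eg)$ for a fixed element $e$ of the group algebra over such an extension.
It follows that $A_0$ is a finite $\Lambda$-algebra, and that $T_1,T_2$ are continuous with values in $A_0$.
At the point $A_0\to A\to E$ they specialize to the traces of $\rho_1$ and $\rho_2$.

Let $\kappa:G_{F,S}\to\Z_p$ be a surjection with $\kappa(cgc)=-\kappa(g)$, and let $\psi=(1+Y)^\kappa$.
The pair $(\rho_{1,A}\otimes\psi,\rho_{2,A})$ defines a map $R_0\to A[[Y]]$.
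The induced map from $P$ takes values in $A_0[[Y]]$, and it kills $\mathfrak a$ by $(\ast)$.

Let $y:A_0\to\Qpbar$ be a point whose weight is a character of finite order, and at which $T_1$ and $T_2$ are traces of irreducible representations $\rho_{1,y}$ and $\rho_{2,y}$.
Such points are Zariski dense in $\operatorname{Spec}A_0$.
Let $\psi_p$ be the character of order $p$ obtained by putting $Y=\zeta_p-1$.
Specializing at $Y=0$ and at $Y=\zeta_p-1$, we get two points in the support of $\HH$, both with weights of finite order.
By Proposition \ref{hida} and its proof, there are isobaric sums $\Pi$ and $\Pi'$ of cuspidal representations such that
\[ r_\iota(\Pi)=\rho_{1,y}\oplus\rho_{2,y},\qquad r_\iota(\Pi')=(\rho_{1,y}\otimes\psi_p)\oplus\rho_{2,y}. \]

Suppose that $\Pi$ is cuspidal.
The sums $\boxplus_{a\bmod p}\Pi\otimes\psi_p^a$ and $\boxplus_{a\bmod p}\Pi'\otimes\psi_p^a$ have the same Satake parameters.
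By \cite{JS}, it follows that $\Pi'\simeq\Pi\otimes\psi_p^a$ for some $a$.
The Hodge--Tate weights of $\rho_{1,y}$ and $\rho_{2,y}$ are disjoint.
So $\rho_{1,y}\otimes\psi_p\simeq\rho_{1,y}\otimes\psi_p^a$ and $\rho_{2,y}\simeq\rho_{2,y}\otimes\psi_p^a$.
Taking determinants, we find that $p$ divides both $(a-1)n_1$ and $an_2$.
This is impossible, since $p>n$.

So $\Pi$ is not cuspidal.
As the $\rho_{i,y}$ are irreducible, they are the Galois representations of the two cuspidal constituents of $\Pi$, suitably twisted.
These are unramified outside $S$, and they are $\iota$-ordinary by the proof of Proposition \ref{hida}.
Thus $T_i$, together with the characters occurring in it, defines a morphism $\operatorname{Spec}A_0\to\operatorname{Spec}P_{n_i}$ which sends a dense set of points to cuspidal points.
Its image lies in $\Xscr_{n_i}$ and contains the point attached to $\rho_i$.
The family $\operatorname{Spec}A_0$ has the properties required in the last assertion of the theorem.
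\end{proof}

\subsection{A classical consequence, including non-regular weights}

\begin{proof}[Proof of Theorem \ref{thmB}]
Twist by an algebraic Hecke character, ramified only at split places, so that the cuspidal points of $\Xscr_{n_i}$ become conjugate self-dual \cite[\S4.1]{CHT}.
Since $F/F^+$ is unramified at the finite places, $d$ is even.
So there is a definite unitary group in $n_i$ variables which is quasi-split at all finite places, and the cuspidal points descend to it \cite{Lab}.

By Theorem \ref{thmA}, the twist of $\rho_i$ is a point of a Hida family of this group.
Its weight is arithmetic and dominant, so it is classical by the control theorem \cite[\S2]{Ger}.
Its base change is cuspidal because $\rho_i$ is irreducible.
Undoing the twist gives $\pi_i$.

A cuspidal representation of $\GL_n(\A_F)$ with Galois representation $\rho$ would have almost everywhere the same Satake parameters as an isobaric sum of twists of $\pi_1$ and $\pi_2$.
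This is excluded by \cite{JS}.
\end{proof}

\end{document}
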